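\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hit}{\mathcal H}
\newcommand{\bi}{\mathbf i}
\newcommand{\cL}{\mathcal L}
\newcommand{\bd}{\partial\mathbb H^2}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title[Pressure diameter for triangle groups]{Hitchin components of triangle groups\\ have finite pressure diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hitchin component of a hyperbolic triangle group has finite diameter for the pressure metric. This answers a question in Canary's survey on Hitchin representations of Fuchsian groups. The result holds in every rank, and the metric completion is in fact compact. For a closed surface, we prove that every family of Hitchin representations with uniformly bi-Lipschitz renormalized length spectra is totally bounded for the pressure metric. This applies to all convex projective structures lying over a compact subset of Teichm\"uller space. The main step bounds the pressure form on such a family by the pullback of a round metric under an explicit map.
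\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the size of Hitchin components in the \emph{pressure metric}. Bridgeman, Canary, Labourie and Sambarino \cite{BCLS} introduced this metric as a higher rank version of the Weil--Petersson metric, and Bridgeman, Canary and Sambarino \cite{BCS} proposed the study of its large scale geometry and its completion. Triangle groups are a natural test case. They have no Fuchsian deformations, but they do have Hitchin deformations \cite{CG,ALS}, and in $\mathrm{PGL}(3,\R)$ the Hitchin component of a triangle reflection group is often a line. Canary \cite[Section 5]{Can} records that it is unknown whether even these lines have finite diameter. We prove that they do, and that the same is true in every rank.

Let us set up the statements. Let $S$ be a closed oriented surface of genus at least two, let $\Gamma=\pi_1(S)$, and let $\Hit_d(S)$ be the Hitchin component in $\mathrm{PSL}(d,\R)$, where $d\geq3$. Write $\lambda$ for the Jordan projection and $\omega_k(x)=x_1+\dots+x_k$ for the fundamental weights. Throughout, we fix a linear functional
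\[
\phi=c_1\omega_1+\dots+c_{d-1}\omega_{d-1},\qquad c_k\geq0,\qquad \phi\neq0 .
\]
A representation $\rho\in\Hit_d(S)$ has a \emph{length spectrum}, an \emph{entropy} and a \emph{renormalized length spectrum}, given by
\[
\ell_\rho(\gamma)=\phi(\lambda(\rho(\gamma))),\qquad
h(\rho)=\lim_{T\to\infty}\frac1T\log\#\{[\gamma]\mid \ell_\rho(\gamma)\leq T\},\qquad
L_\rho=h(\rho)\ell_\rho .
\]
The \emph{renormalized intersection} $\mathbf J(\rho,\rho')$ is the limit, as $T\to\infty$, of the average of $L_{\rho'}/L_\rho$ over the non-trivial conjugacy classes with $\ell_\rho\leq T$. The \emph{pressure form} $\|\cdot\|^2_{\mathbf P}$ at $\rho$ is the Hessian of $\mathbf J(\rho,\cdot)$ at its minimum $\rho$, and $d_{\mathbf P}$ is the associated path pseudo-metric. The choice $\phi=\omega_1$ gives the Riemannian metric of \cite{BCLS}. The Hilbert length and the Finsler lengths of \cite{BHMM} are also of the above form.

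A \emph{triangle group} is the group generated by the reflections in the sides of a compact hyperbolic triangle with angles $\pi/p,\pi/q,\pi/r$, or its orientation preserving subgroup. Its Hitchin component carries a pressure form, and we measure distances by paths inside that component.

\begin{thm}[Finite Diameter for Triangle Groups]\label{thm:triangle}
Let $\Lambda$ be a triangle group and $d\geq3$. The Hitchin component $\Hit_d(\Lambda)$ is totally bounded for the pressure metric. In particular, it has finite diameter and its metric completion is compact. Moreover, the renormalized length spectrum extends continuously to the completion.
\end{thm}

\begin{rem}
By the last assertion, the completion maps onto the closure of the set of renormalized length spectra. This closure is the version for $\phi$ of Parreau's compactification \cite{Par}. The comparison of the two spaces was suggested in \cite{BCS}.
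\end{rem}

We deduce Theorem \ref{thm:triangle} from a result on closed surfaces. Fix a hyperbolic metric on $S$, with length spectrum $\ell_0$. A subset of $\Hit_d(S)$ is \emph{Thurston bounded} if, for some $D\geq1$, all its elements satisfy
\begin{equation}\label{eq:bilip}
D^{-1}\ell_0\leq L_\rho\leq D\,\ell_0 .
\end{equation}
Equivalently, it is bounded for the symmetrization of the Thurston metric of \cite{CDPW}. Such a set need not have compact closure, and the entropy can tend to zero on it.

\begin{thm}\label{thm:main}
Every Thurston bounded subset of $\Hit_d(S)$ is totally bounded for $d_{\mathbf P}$.
\end{thm}

Here are two families to which this applies. Recall that Labourie and Loftin \cite{Lab2,Lof} identify $\Hit_3(S)$ with the bundle of holomorphic cubic differentials over the Teichm\"uller space $\mathcal T(S)$.

\begin{thm}\label{thm:cubic}
The following sets are totally bounded for $d_{\mathbf P}$.
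\begin{enumerate}
\item The part of $\Hit_3(S)$ lying over a compact subset of $\mathcal T(S)$.
\item Any sequence in $\Hit_d(S)$ whose Hilbert geodesic currents converge projectively to a current with positive systole.
\end{enumerate}
\end{thm}

By (1), Mumford compactness and mapping class group invariance, a sequence of convex projective structures can move arbitrarily far from the Fuchsian locus only if the underlying Riemann surfaces leave every compact subset of moduli space.

Our starting point is an idea of Dai and Martone \cite[Section 5]{DM}. Using work of Tholozan \cite{Tho}, they observed that \eqref{eq:bilip} holds along rays of cubic differentials, although the lengths themselves blow up. They used this to keep a thermodynamic invariant, the correlation number, under uniform control along such rays. We show that \eqref{eq:bilip} also controls the pressure form. This form is a variance, so it requires uniform decay of correlations, and \eqref{eq:bilip} provides no uniform H\"older estimate. We obtain uniform bounds on total variation instead, from total positivity. The outcome is the following comparison.

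\begin{thm}[Comparison Theorem]\label{thm:comparison}
There is a real analytic map $\Phi$ from $\Hit_d(S)$ to the unit sphere of a Euclidean space, definable in the real exponential field, with the following property. For every Thurston bounded set there is a constant $C$ such that
\[
\|v\|_{\mathbf P}\leq C\,|d\Phi(v)|
\]
for all vectors $v$ tangent to $\Hit_d(S)$ at points of that set.
\end{thm}

The map $\Phi$ is the radial compactification of the logarithms of finitely many minors. Total boundedness then follows from o-minimality, with no need to construct paths by hand. This matters for triangle groups, which have no simple closed curves to deform along.

The closest earlier work is that of Blayac, Hamenst\"adt, Marty and Monti \cite{BHMM}. They use total positivity to bound derivatives of lengths, and prove that grafting rays issuing from the Fuchsian locus have finite pressure length. Their rays degenerate to currents with zero systole, so they lie in the regime complementary to ours. Fioravanti, Hamenst\"adt, J\"ackel and Zhang \cite{FHJZ} proved that quasi-Fuchsian space has finite pressure diameter. For triangle groups, Nie \cite{Nie} showed that the entropy tends to zero at infinity when $d=3$, and Burger, Iozzi, Parreau and Pozzetti \cite{BIPP} showed that the limiting currents have positive systole. In contrast with Theorem \ref{thm:triangle}, Dai and Eptaminitakis \cite{DE} found orbifold families of infinite length for the covariance metric on Blaschke metrics. Our use of functions of bounded variation follows Lasota--Yorke \cite{LY} and Hofbauer--Keller \cite{HK}, and bounding lengths of paths by tameness goes back at least to Kurdyka \cite{Kur}.

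We do not settle whether the whole of $\Hit_d(S)$ has finite diameter, which is Question 2 of \cite{BHMM}. Our constants depend on $D$.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects background. In Section \ref{sec:coding} we encode length spectra by finitely many totally positive matrices and define $\Phi$. Section \ref{sec:variance} contains the uniform variance estimate. We prove Theorems \ref{thm:comparison} and \ref{thm:main} in Section \ref{sec:bounded}, and Theorems \ref{thm:triangle} and \ref{thm:cubic} in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

We recall the facts we need on Hitchin representations in \S\ref{ssec:hitchin} and on the pressure form in \S\ref{ssec:pressure}. In \S\ref{ssec:positivity} we derive a monotonicity lemma from positivity, and in \S\ref{ssec:tame} we state the input from o-minimality. We write $A\asymp B$ when $A/B$ lies between two positive constants. The fixed hyperbolic metric identifies $\Gamma$ with a group of isometries of $\mathbb H^2$.

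\subsection{Hitchin representations}\label{ssec:hitchin}
A Hitchin representation $\rho$ is irreducible, and $\rho(\gamma)$ has eigenvalues of distinct moduli for $\gamma\neq1$. There is a H\"older, equivariant, positive map $\xi=(\xi^1,\dots,\xi^{d-1})$ from $\bd$ to the flag variety, which sends the attracting point of $\gamma$ to the attracting flag of $\rho(\gamma)$ \cite{Lab,FG}.

The fundamental weights are positive on the non-zero vectors of the closed Weyl chamber, so $\phi\asymp\omega_1$ there. The first simple root has entropy one \cite{PS}. Hence $h$ is bounded above on $\Hit_d(S)$.

We lift the Hitchin component to $\mathrm{SL}(d,\R)$. The traces of suitable elements $\gamma_1,\dots,\gamma_r$ then give a real analytic embedding $\tau$ of $\Hit_d(S)$ onto a closed semialgebraic subset of $\R^r$; see \cite{RS}. Definability always refers to these coordinates. A continuous semialgebraic function on a closed semialgebraic set has at most polynomial growth \cite[Proposition 2.6.2]{BCR}. Applying this to $F$ and $1/F$, we find that every positive continuous semialgebraic function $F$ on $\Hit_d(S)$ satisfies
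\begin{equation}\label{eq:loj}
|\log F(\rho)|\leq C\log(2+|\tau(\rho)|)\leq C'\Big(1+\sum_j\ell_\rho(\gamma_j)\Big).
\end{equation}

\subsection{Symbolic dynamics and the pressure form}\label{ssec:pressure}
We use the Bowen--Series coding \cite{BS,Ser,AF}. It consists of finitely many closed arcs $X_i$ with disjoint interiors covering $\bd$, and elements $g_i\in\Gamma$, such that each $g_i^{-1}X_i$ is a union of arcs $X_j$. We write $i\to j$ when $X_j\subset g_i^{-1}X_i$. For a path $w=(i_0,\dots,i_n)$ with $n$ steps in this graph, we set
\[
g_w=g_{i_0}\cdots g_{i_{n-1}},\qquad X_w=g_wX_{i_n}.
\]
For fixed $n$, the arcs $X_w$ have disjoint interiors. The graph is aperiodic, and the map equal to $g_i^{-1}$ on $X_i$ has an expanding iterate. With finitely many exceptions, $w\mapsto[g_w]$ is a bijection from primitive cycles, up to rotation, to primitive conjugacy classes. Every non-trivial conjugacy class has a power of the form $[g_w]$ with $w$ a cycle.

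Let $(\Omega,\sigma)$ be the shift on bi-infinite paths $\bi=(i_n)$, and let $[w]$ be the cylinder of paths with $(i_0,\dots,i_n)=w$. We write $u\sim u'$ if two H\"older functions on $\Omega$ are cohomologous. By Liv\v sic's theorem, this means that they have the same sums over cycles. A \emph{reparametrization function} for $\rho$ is a H\"older function $f$ whose sum over each cycle $w$ is $\ell_\rho(g_w)$. Such functions can locally be chosen to vary analytically with $\rho$ \cite{BCLS}. The topological pressure of $-hf$ is zero, where $h=h(\rho)$. Let $\mu$ be the equilibrium state of $-hf$, so that $\int hf\,d\mu$ is the entropy of $\mu$. If $v$ is a tangent vector at $\rho$ and $\psi=\partial_v(hf)$, then
\begin{equation}\label{eq:pressure}
\int\psi\,d\mu=0,\qquad \|v\|_{\mathbf P}^2=\frac{\Var(\psi)}{\int hf\,d\mu},\qquad\text{where }\ \Var(u)=\sum_{n\in\mathbb Z}\Cov_\mu(u,u\circ\sigma^n).
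\end{equation}
See \cite{McM,BCLS} and \cite[Chapter 4]{PP}. The function $\Var^{1/2}$ is a seminorm which vanishes on coboundaries.

Formula \eqref{eq:pressure} remains valid when $\sigma$ is replaced by an iterate. We may therefore assume that $|g_i'|\leq1/2$ on $X_j$ whenever $i\to j$. Fix $N$ such that any two vertices are joined by a path with exactly $N$ steps. Taking small neighborhoods, we choose open arcs $U_i\supset X_i$ with
\begin{equation}\label{eq:nested}
g_i\overline{U_j}\subset U_i\qquad\text{whenever } i\to j .
\end{equation}
This is an open condition, so we may assume that the two endpoints of $U_i$ are distinct attracting points of elements of $\Gamma$.

\subsection{Positivity and monotonicity}\label{ssec:positivity}
Let $U$ be a positively oriented open arc from $u^-$ to $u^+\neq u^-$. A basis $e_1,\dots,e_d$ of $\R^d$ is \emph{adapted to $U$} if $e_a$ spans $\xi^a(u^-)\cap\xi^{d+1-a}(u^+)$ for each $a$, and the lines $\xi^1(x)$, $x\in U$, are spanned by vectors with positive coordinates. Adapted bases exist, and are unique up to a positive diagonal matrix and a global sign. We use positivity of $\xi$ in the following standard form.

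\begin{thm}[{Fock--Goncharov \cite[Theorem 1.15 and Section 9]{FG}}]\label{thm:FG}
If $\overline V\subset U$, then the matrix expressing a basis adapted to $V$ in a basis adapted to $U$ is, up to a global sign, totally positive: all its minors are positive.
\end{thm}

Fix $1\leq k\leq d-1$, and let $\mathcal I$ be the set of $k$-element subsets of $\{1,\dots,d\}$. It is a distributive lattice for the componentwise order on increasing sequences. Let $I_-$ and $I_+$ be its least and greatest elements. Fix a basis adapted to $U$. For $x\in U$, let $q(x)\in\R^{\mathcal I}$ be the Pl\"ucker vector of $\xi^k(x)$. For $y\notin\overline U$, let $p(y)\in\R^{\mathcal I}$ be the coordinate vector of a decomposable $k$-form with kernel $\xi^{d-k}(y)$. The proof below shows that these vectors can be taken positive, and we normalize them to have sum one. For positive $b,b'\in\R^{\mathcal I}$, let $b*b'$ be the probability vector proportional to $(b(I)b'(I))_I$.

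\begin{lem}[Monotonicity lemma]\label{lem:monotone}\leavevmode
\begin{enumerate}
\item If $I\leq I'$, then $q(x)(I')/q(x)(I)$ is non-decreasing along $U$, and $p(y)(I')/p(y)(I)$ is non-decreasing along $\bd\setminus\overline U$.
\item If $b$ is a positive decomposable vector, then each coordinate of $x\mapsto b*q(x)$ and of $y\mapsto b*p(y)$ has total variation at most $2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta(I,J)$ denote the $k\times k$ minors of a totally positive matrix. If $I'$ covers $I$ and $J'$ covers $J$, then the Desnanot--Jacobi identity gives
\[
\Delta(I,J)\Delta(I',J')-\Delta(I,J')\Delta(I',J)=\Delta(I\cap I',J\cap J')\,\Delta(I\cup I',J\cup J')>0 .
\]
Multiplying along chains, we get $\Delta(I,J)\Delta(I',J')\geq\Delta(I,J')\Delta(I',J)$ whenever $I\leq I'$ and $J\leq J'$.

For $x<x'$ in $U$, apply Theorem \ref{thm:FG} to $(x,x')\subset U$. The vectors $\Delta(\cdot,I_-)$ and $\Delta(\cdot,I_+)$ are proportional to $q(x)$ and $q(x')$. For $y<y'$ in $\bd\setminus\overline U$, apply it to $U\subset(y',y)$. The vectors $\Delta(I_-,\cdot)$ and $\Delta(I_+,\cdot)$ are proportional to $p(y)$ and $p(y')$. This proves positivity and (1).

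Every positive decomposable vector $b$ satisfies $b(I\wedge J)b(I\vee J)\geq b(I)b(J)$. Indeed, it is enough to check this when $I$ and $J$ both cover $I\wedge J$, and then it follows from the three-term Pl\"ucker relation. So $b*q(x)$ satisfies the same inequality, and by the FKG inequality \cite{FKG} increasing functions on $\mathcal I$ are positively correlated for this measure. For $x<x'$, the density of $b*q(x')$ with respect to $b*q(x)$ is increasing by (1). Hence the mass of every upper set of $\mathcal I$ is non-decreasing in $x$. A singleton is a difference of two upper sets, which proves (2) for $q$. The proof for $p$ is the same.
\end{proof}

\subsection{Tame paths}\label{ssec:tame}
The word \emph{definable} refers to the real exponential field, which is o-minimal \cite{Wil}.

\begin{lem}\label{lem:tame}
Let $Z\subset\R^r$ be definable and let $\Psi\colon Z\to\R^s$ be continuous and definable. There is a number $K$ such that, for every closed cube $B\subset\R^s$ with sides parallel to the axes, the set $\Psi^{-1}(B)$ has at most $K$ connected components. Moreover, any two points of a component are joined in it by a continuous path, $C^1$ outside a finite set, along which each coordinate of $\Psi$ has at most $K$ intervals of monotonicity.
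\end{lem}

\begin{proof}
The sets $\Psi^{-1}(B)$ form a definable family. By definable triviality \cite[Chapter 9]{vdD}, the parameter space splits into finitely many pieces over which the family is definably a product. Triangulate one fiber over each piece \cite[Chapter 8]{vdD}. This bounds the number of components. Two points of a component are joined by a piecewise linear path with a bounded number of segments in the triangulation, and these paths form a definable family. The monotonicity theorem, in its uniform and $C^1$ forms \cite[Chapters 3 and 7]{vdD}, finishes the proof.
\end{proof}

\section{A positive coding of the length spectrum}\label{sec:coding}

In this section we define $\Phi$, and we express a reparametrization function and its derivative in terms of $\Phi$.

\subsection{The map $\Phi$}
For each $i$, fix an attracting point $u_i\in U_i$ of an element of $\Gamma$. Given $\rho$, choose the basis adapted to $U_i$ which has determinant $\pm1$ and for which $e_1+\dots+e_d$ spans $\xi^1(u_i)$. It is unique up to a global sign. For $i\to j$, consider the matrix of $\rho(g_i)$ from the basis of $U_j$ to the basis of $U_i$. By \eqref{eq:nested} and Theorem \ref{thm:FG}, it equals $\pm A_{ij}$ for a totally positive matrix $A_{ij}$.

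The matrix $A_{ij}$ depends only on the conjugacy class of $\rho$. It is built from $\rho(g_i)$ and the attracting flags of finitely many elements, so its entries are analytic semialgebraic functions on $\Hit_d(S)$. Set
\[
M^k_{ij}=\textstyle\bigwedge^kA_{ij},\qquad a^k_{ij}(I,J)=\log M^k_{ij}(I,J).
\]
Let $a=a(\rho)$ be the vector of all the numbers $a^k_{ij}(I,J)$, for $1\leq k\leq d-1$, and define
\[
R=\sqrt{1+|a|^2},\qquad \Phi=\frac{(a,1)}{R}.
\]
Then $\Phi$ is analytic and definable, and takes values in the unit sphere. For a path $w$, let $A_w$ and $M^k_w$ be the products of the corresponding matrices along $w$. If $w$ is a cycle, then $A_w$ is conjugate to $\pm\rho(g_w)$, and the logarithm of the spectral radius of $M^k_w$ is $\omega_k(\lambda(\rho(g_w)))$.

\subsection{Reparametrization functions}
Write $p_i$ and $q_i$ for the vectors of \S\ref{ssec:positivity} in the basis of $U_i$, and omit $k$ from the notation when it is fixed. By equivariance, for $i\to j$,
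\begin{equation}\label{eq:equiv}
M_{ij}\,q_j(x)\ \text{ is proportional to }\ q_i(g_ix),\qquad
p_i(y)M_{ij}\ \text{ is proportional to }\ p_j(g_i^{-1}y).
\end{equation}
For a path $w=(i_0,\dots,i_n)$ with $n\geq1$, let
\[
Y_w=g_w^{-1}(\bd\setminus U_{i_0})\subset\bd\setminus\overline{U_{i_n}} .
\]
Given $\bi\in\Omega$, the arcs $X_{(i_0,\dots,i_n)}$ are nested and shrink exponentially to a point $x(\bi)$. Likewise, the arcs $Y_{(i_{-n},\dots,i_0)}$ shrink exponentially to a point $y(\bi)$. Both points are moved by $g_{i_0}^{-1}$ under the shift. Put $q(\bi)=q_{i_0}(x(\bi))$ and $p(\bi)=p_{i_0}(y(\bi))$, and define
\[
f^k(\bi)=\log\|M_{i_0i_1}q(\sigma\bi)\|_1,\qquad f=\sum_kc_kf^k .
\]
On a periodic sequence, $q$ and $p$ are the Perron eigenvectors of $M_w$. So $f$ is a reparametrization function for $\rho$.

Next, for $i\to j$, $y\notin\overline{U_i}$ and $x\in U_j$, let $\pi_{ij}(y,x)$ be the probability vector on $\mathcal I\times\mathcal I$ proportional to
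\[
p_i(y)(I)\,M_{ij}(I,J)\,q_j(x)(J).
\]
Set $\pi^k(\bi)=\pi_{i_0i_1}(y(\bi),x(\sigma\bi))$. By \eqref{eq:equiv}, the two marginals of $\pi^k(\bi)$ are $p(\bi)*q(\bi)$ and $p(\sigma\bi)*q(\sigma\bi)$. Let $s^k(\bi)$ be the conditional entropy of $J$ given $I$ under $\pi^k(\bi)$. It lies between $0$ and $\log\#\mathcal I$.

For a vector $z=\big((z^k_{ij}(I,J)),z_0\big)$ in the target space of $\Phi$, define a H\"older function on $\Omega$ by
\[
E_z(\bi)=\sum_kc_k\Big(\sum_{I,J}\pi^k(\bi)(I,J)\,z^k_{i_0i_1}(I,J)+z_0\,s^k(\bi)\Big).
\]
It depends on $\rho$ and is linear in $z$. It satisfies $|E_z|\leq C|z|$, with $C$ independent of $\rho$.

\begin{lem}\label{lem:cohomology}
For every tangent vector $v$ at $\rho$, we have $f/R\sim E_{\Phi(\rho)}$ and $\partial_v(f/R)\sim E_{d\Phi(v)}$.
\end{lem}

\begin{proof}
Under $\pi^k(\bi)$, the conditional probability of $J$ given $I$ is
\[
e^{-f^k(\bi)}\,M_{i_0i_1}(I,J)\,\frac{q(\sigma\bi)(J)}{q(\bi)(I)} .
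\]
Take logarithms and integrate against $\pi^k(\bi)$. With $H=\sum_I(p*q)(I)\log q(I)$, this gives
\[
f^k=\sum_{I,J}\pi^k(I,J)\,a^k_{i_0i_1}(I,J)+s^k+H\circ\sigma-H .
\]
Thus $f\sim E_{(a,1)}$, which is the first claim.

By the formula for the derivative of a simple eigenvalue, the derivative of the logarithm of the spectral radius of $M^k_w$ is the sum over the cycle $w$ of $\sum_{I,J}\pi^k(I,J)\,\partial_va^k_{i_0i_1}(I,J)$. Hence $\partial_vf\sim E_{(\partial_va,0)}$. The second claim follows by the quotient rule and linearity in $z$.
\end{proof}

\section{Uniform variance bounds}\label{sec:variance}

This section is devoted to the following statement.

\begin{prop}\label{prop:variance}
For every $D_0$ there is a constant $C$ such that, if $h(\rho)R(\rho)\leq D_0$, then $\|v\|_{\mathbf P}\leq C|d\Phi(v)|$ for all tangent vectors $v$ at $\rho$.
\end{prop}

We assume $hR\leq D_0$ throughout the section. The constants $C,c>0$ and $\theta\in(0,1)$, and those implicit in $\asymp$, may change from line to line. They depend on $D_0$, $d$, $\phi$ and the coding, but not on $\rho$.

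\subsection{Decay of correlations}
Let $X$ be the disjoint union of the arcs $X_j$. For $F\colon X\to\R$, let $\var F$ be the sum of its total variations on these arcs. For a path $w$ with $n$ steps ending at $j$, and for $x\in X_j$, set
\[
G_w(x)=\exp\Big(-h\sum_kc_k\log\|M_w^kq_j(x)\|_1\Big).
\]
The function $f$ depends only on the future, and the transfer operator $\cL$ of $-hf$ acts on functions on $X$ by
\[
\cL^nF(x)=\sum_wG_w(x)F(g_wx),\qquad x\in X_j,
\]
where the sum is over the paths with $n$ steps ending at $j$. The Ruelle--Perron--Frobenius theorem \cite{PP} gives a non-atomic probability measure $m$ with $\cL^*m=m$ and a uniform limit $F_0=\lim\cL^n1$. The marginal of $\mu$ on the future is $F_0\,m$.

\begin{lem}\label{lem:gibbs}
For every path $w$ with $n$ steps, we have $\var(\log G_w)\leq C$ and
\[
\mu[w]\asymp m(X_w)\asymp G_w,\qquad \mu[w]\leq C\theta^n .
\]
Moreover, $\mu[ww']\asymp\mu[w]\mu[w']$ whenever $w'$ begins where $w$ ends, and $\int hf\,d\mu\asymp1$.
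\end{lem}

\begin{proof}
All entries of the matrices $M_{ij}$ lie in $[e^{-R},e^R]$. Thus $|hf|\leq C$. By \eqref{eq:equiv}, the functions $\log\big(q_j(I)/q_j(I_-)\big)$ take values in $[-2R,2R]$ on $X_j$. They are monotone by Lemma \ref{lem:monotone}, so each has variation at most $4R$.

For any positive covector $b$, the function $\log(b\cdot q_j)$ is a Lipschitz function of these logarithms, with constant at most $2$ for the supremum norm. Taking $b=(1,\dots,1)M_w$ gives $\var(\log G_w)\leq ChR\leq C$.

Next, $m(X_j)=\int\cL^N1_{X_j}\,dm\geq c$. Therefore $m(X_w)=\int_{X_j}G_w\,dm\asymp G_w$, where $j$ is the last vertex of $w$. Summing over $w$, and using $N$ further steps for the lower bound, we get $\cL^n1\asymp1$. Hence $F_0\asymp1$ and $\mu[w]\asymp G_w$. The identity $G_{ww'}=(G_w\circ g_{w'})\,G_{w'}$ gives the estimate for $\mu[ww']$.

It follows that each extension of $w$ by $N$ steps carries a fraction at least $c$ of $\mu[w]$. There are at least two such extensions, so each carries a fraction at most $1-c$. Hence $\mu[w]\leq C\theta^n$. The entropy of $\mu$ therefore lies between $-\log\theta$ and the topological entropy of $\sigma$.
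\end{proof}

\begin{lem}\label{lem:mixing}
Let $u$ and $u'$ be functions on $\Omega$ bounded by $1$. Suppose that $u$ depends only on $i_0,\dots,i_l$, and that $u'$ depends only on the $i_t$ with $t\geq l+n$. Then $|\Cov_\mu(u,u')|\leq C\theta^n$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:gibbs}, the variation and the supremum of $G_w\cdot F\circ g_w$ are at most
\begin{equation}\label{eq:branch}
C\,m(X_w)\var_{X_w}F+C\int_{X_w}|F|\,dm .
\end{equation}
Summing over $w$ gives the Lasota--Yorke inequality
\begin{equation}\label{eq:LY}
\var(\cL^nF)\leq C\theta^n\var F+C\int|F|\,dm .
\end{equation}
In particular, $\var F_0\leq C$. If $F\geq0$, then at every point
\[
\cL^{n+N}F\geq c\sum_wm(X_w)\inf_{X_w}F\geq c\int F\,dm-C\theta^n\var F ,
\]
where $w$ ranges over all paths with $n$ steps.

Now let $\int F\,dm=0$. The last inequality gives a common lower bound for the images of the positive and negative parts of $F$. Subtracting it from both and integrating, we obtain
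\begin{equation}\label{eq:L1}
\int|\cL^{n+N}F|\,dm\leq(1-c)\int|F|\,dm+C\theta^n\var F .
\end{equation}
Consider the norm $\var F+K\int|F|\,dm$, with $K=2C/c$ for the constants in \eqref{eq:LY} and \eqref{eq:L1}. For $n$ large, independently of $\rho$, these inequalities show that $\cL^{n+N}$ contracts this norm by the factor $1-c/2$ on functions of mean zero. The norm dominates the supremum norm up to a constant, and the powers of $\cL$ are uniformly bounded for it. Hence, if $\int F\,dm=0$,
\[
\sup|\cL^nF|\leq C\theta^n(\var F+\sup|F|).
\]

Apply this to $F=\cL^l(uF_0)-\big(\int u\,d\mu\big)F_0$. Since $u$ is constant on the cylinders with $l$ steps, \eqref{eq:branch} applied to $F_0$ shows that $\var F+\sup|F|\leq C$. Writing $u'=u''\circ\sigma^{l+n}$, we conclude that
\[
|\Cov_\mu(u,u')|=\Big|\int u''\,\cL^nF\,dm\Big|\leq C\theta^n .\qedhere
\]
\end{proof}

\subsection{Approximation by locally constant functions}
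We have no uniform modulus of continuity for $\pi^k$. Monotonicity shows, however, that it depends only weakly on distant coordinates \emph{on average}.

\begin{lem}\label{lem:approx}
For each $k$ and $n\geq1$ there is a function $\pi_n$ on $\Omega$, with values in probability vectors and depending only on $i_{-n},\dots,i_{n+1}$, such that
\[
\int\|\pi^k-\pi_n\|_1\,d\mu\leq Cn\theta^n .
\]
\end{lem}

\begin{proof}
Under $\pi_{ij}(y,x)$, the law of $I$ given $J$ does not depend on $x$, and the law of $J$ is $p_j(g_i^{-1}y)*q_j(x)$. By Lemma \ref{lem:monotone}, the map $x\mapsto\pi_{ij}(y,x)$ has total variation at most $C$ in $\ell^1$, for each $y$. Symmetrically, the map $y\mapsto\pi_{ij}(y,x)$ has total variation at most $C$, for each $x$.

We claim that a point $y$ lies in $Y_w$ for at most $Cn$ paths $w$ with $n$ steps ending at a given vertex $j$. Fix $x\in X_j$ and a base point $o\in\mathbb H^2$. If $y\in Y_w$ and $w$ starts at $i$, then $g_wx\in X_i$ and $g_wy\notin U_i$. These two points are a definite distance apart on the circle. So the geodesic from $y$ to $x$ passes within a bounded distance of $g_w^{-1}o$. The point $g_w^{-1}o$ is also within distance $Cn$ of $o$, which leaves at most $Cn$ possibilities for $g_w$. Finally, $g_w$ determines $X_w=g_wX_j$, and hence $w$. This proves the claim.

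Choose points $x_w\in X_w$ and $y_w\in Y_w$ for every path $w$. Given $\bi$, let $w=(i_{-n},\dots,i_0)$ and $w'=(i_1,\dots,i_{n+1})$, and set $\pi_n(\bi)=\pi_{i_0i_1}(y_w,x_{w'})$. Then
\[
\|\pi^k(\bi)-\pi_n(\bi)\|_1\leq\osc_{X_{w'}}\pi_{i_0i_1}(y(\bi),\cdot)+\osc_{Y_w}\pi_{i_0i_1}(\cdot,x_{w'}).
\]
To integrate the first term, condition on all the $i_t$ with $t\leq0$. By Lemma \ref{lem:gibbs}, each $w'$ has conditional probability at most $C\theta^n$. The arcs $X_{w'}$ have disjoint interiors, so the oscillations sum to at most $C$.

To integrate the second term, condition on $i_0$ and $w'$. Each $w$ has conditional probability at most $C\theta^n$. By the claim, the oscillations sum to at most $Cn$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:variance}}
We first show that
\begin{equation}\label{eq:varE}
\Var(E_z)\leq C|z|^2 .
\end{equation}
Let $|z|=1$. Conditional entropy is a $\frac12$-H\"older function of the joint law. So Lemma \ref{lem:approx} and Jensen's inequality provide bounded functions $u_n$, depending only on $i_{-n},\dots,i_{n+1}$, with $\int|E_z-u_n|\,d\mu\leq C\theta^n$. For $t\geq4$, take $n=\lfloor t/4\rfloor$. Replacing $E_z$ by $u_n$ in $\Cov_\mu(E_z,E_z\circ\sigma^t)$ changes it by at most $C\theta^n$. By Lemma \ref{lem:mixing} and shift invariance,
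\[
|\Cov_\mu(u_n,u_n\circ\sigma^t)|\leq C\theta^{t-2n-1}.
\]
Summing over $t$ proves \eqref{eq:varE}.

Now write $hf=(hR)(f/R)$. By Lemma \ref{lem:cohomology},
\[
\psi=\partial_v(hf)\sim hR\,E_{d\Phi(v)}+\beta E_{\Phi(\rho)},\qquad\text{where }\beta=\partial_v(hR).
\]
By Lemma \ref{lem:gibbs}, $\int E_{\Phi(\rho)}\,d\mu=(hR)^{-1}\int hf\,d\mu\geq c$. Since $\int\psi\,d\mu=0$, it follows that $|\beta|\leq C|d\Phi(v)|$. As $|\Phi|=1$, inequality \eqref{eq:varE} gives $\Var(\psi)\leq C|d\Phi(v)|^2$. The denominator in \eqref{eq:pressure} is bounded below by Lemma \ref{lem:gibbs}, and the proposition follows. \qed

\section{Total boundedness}\label{sec:bounded}

The entropy is not known to be definable, so we replace the condition $hR\leq D_0$ by finitely many inequalities. Let
\[
Z_n=\big\{\rho\in\Hit_d(S)\ \big|\ \text{all entries of $A_w$ are at least $e^{R(\rho)}$, for every path $w$ with $n$ steps}\big\}.
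\]
This set is definable.

\begin{lem}\label{lem:Zn}
The function $hR$ is bounded on each $Z_n$, and every Thurston bounded set is contained in some $Z_n$.
\end{lem}

\begin{proof}
Let $\rho\in Z_n$ and let $w$ be a cycle with $l$ steps. Its $n$-th power is a concatenation of $l$ paths with $n$ steps, so all entries of $A_w^n$ are at least $e^{lR}$. Since $\phi\asymp\omega_1$, we get $\ell_\rho(g_w)\geq clR/n$. The pressure of $-hf$ vanishes, so $h\leq Cn/R$.

Now let $\rho$ satisfy \eqref{eq:bilip}, and allow the constants to depend on $D$. By \eqref{eq:loj} and the upper bound for $h$, we have $R\leq C(1+1/h)\leq C'/h$. Let $w$ be a path with $n\geq2$ steps, and close it to a cycle $w'$ with $n+N$ steps. The element $g_{w'}$ contracts an arc by at least $2^n$, so $\ell_0(g_{w'})\geq cn$. Therefore
\[
\omega_1(\lambda(\rho(g_{w'})))\geq c\,\ell_\rho(g_{w'})\geq\frac{c'n}{h}\geq c''nR .
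\]
It follows that the largest entry of $A_w$ is at least $e^{c''nR-CR}$. Looking at the first and last factors of $A_w$, we see that any two of its entries differ by a factor at most $e^{4R}$. So $\rho\in Z_n$ as soon as $c''n\geq C+5$.
\end{proof}

Theorem \ref{thm:comparison} follows at once from Lemma \ref{lem:Zn} and Proposition \ref{prop:variance}. We now prove Theorem \ref{thm:main} in a form which also applies to submanifolds.

\begin{prop}\label{prop:bounded}
Let $W\subset\Hit_d(S)$ be a definable analytic submanifold, and give it the path pseudo-metric of the restricted pressure form. Then every Thurston bounded subset of $W$ is totally bounded.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Zn}, it is enough to treat $Z=W\cap Z_n$. By that lemma and Proposition \ref{prop:variance}, there is a constant $C$ with $\|v\|_{\mathbf P}\leq C|d\Phi(v)|$ at all points of $Z$. Apply Lemma \ref{lem:tame} to $\Phi\colon Z\to\R^s$, and let $K$ be the resulting constant.

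Given $\varepsilon>0$, cover the unit sphere by finitely many cubes $B$ of side $\varepsilon$. Then $Z$ is covered by the finitely many components of the sets $Z\cap\Phi^{-1}(B)$. Two points of one component are joined in it by a path along which each coordinate of $\Phi$ has total variation at most $K\varepsilon$. This path lies in $W$ and has pressure length at most $CsK\varepsilon$. It may fail to be $C^1$ at finitely many points, but the path pseudo-metric is continuous, so the same bound holds for the distance between its endpoints. Since $C$, $s$ and $K$ do not depend on $\varepsilon$, the set $Z$ is totally bounded.
\end{proof}

Theorem \ref{thm:main} is the case $W=\Hit_d(S)$.

\section{Triangle groups and convex projective surfaces}\label{sec:applications}

In this section we verify \eqref{eq:bilip} for the families in the introduction.

\subsection{Geodesic currents}
The space of projective geodesic currents on $S$ is compact, and the intersection form $i$ is continuous \cite{Bon}. A current $\nu$ is \emph{filling} if $i(\nu,\nu')>0$ for all $\nu'\neq0$. This is equivalent to having positive systole \cite{BIPP}. Each $\rho\in\Hit_d(S)$ has a filling \emph{Hilbert current} $\nu_\rho$, such that $i(\nu_\rho,\gamma)$ is the Hilbert length of $\rho(\gamma)$ \cite{MZ}. These intersection numbers determine $\nu_\rho$ \cite{Ota}. Let $\nu_0$ be the Liouville current of the fixed hyperbolic metric.

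\begin{lem}\label{lem:filling}
Suppose that the projective classes of the Hilbert currents of a subset of $\Hit_d(S)$ lie in a compact set of filling classes. Then the subset is Thurston bounded.
\end{lem}

\begin{proof}
The function $i(\nu,\nu')/\big(i(\nu,\nu_0)\,i(\nu_0,\nu')\big)$ depends only on projective classes. It is continuous and positive when $[\nu]$ lies in the given compact set and $[\nu']$ is arbitrary, so it is bounded above and below. Hence $\ell_\rho\asymp i(\nu_\rho,\nu_0)\,\ell_0$, uniformly in $\rho$. Counting conjugacy classes gives $h(\rho)\asymp1/i(\nu_\rho,\nu_0)$, and \eqref{eq:bilip} follows.
\end{proof}

\subsection{Triangle groups}
Let $\Lambda$ be a triangle group and $\Lambda^+$ its orientation preserving subgroup. Choose a torsion-free normal subgroup $\Gamma$ of finite index in $\Lambda$, contained in $\Lambda^+$, and let $S=\mathbb H^2/\Gamma$. Restriction identifies $\Hit_d(\Lambda)$ with the fixed locus of $\Lambda/\Gamma$ in $\Hit_d(S)$ \cite{ALS}. This locus is a connected semialgebraic analytic submanifold. Entropy and renormalized intersection do not change under finite covers, so the pressure form of $\Hit_d(\Lambda)$ is the restriction of that of $\Hit_d(S)$.

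The following fact underlies the results on triangle groups in \cite{BIPP}. We include a proof.

\begin{lem}\label{lem:triangle}
Every non-zero $\Lambda^+$-invariant geodesic current $\nu$ on $S$ is filling.
\end{lem}

\begin{proof}
Otherwise some geodesic of $\mathbb H^2$ crosses no geodesic in the support of $\nu$. Divide the support into the classes of the equivalence relation generated by transverse crossing. If a geodesic crosses no member of a class, then the whole class lies on one side of it. In particular, the closed convex hull of a class is never all of $\mathbb H^2$.

Let $\mathcal C$ and $\mathcal C'$ be distinct classes. The hull of $\mathcal C$ lies on one side of each member of $\mathcal C'$. So no member of $\mathcal C'$ crosses a boundary geodesic of that hull, and the hull of $\mathcal C'$ lies on one side of each such boundary geodesic. Thus the boundary geodesics of all the hulls are pairwise non-crossing. Their closure is a non-empty $\Lambda^+$-invariant geodesic lamination.

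Its projection to $S$ contains the support of a measured lamination, which we average over $\Lambda^+/\Gamma$. Earthquakes along the result give a non-constant path of $\Lambda^+/\Gamma$-invariant hyperbolic structures on $S$. This contradicts the rigidity of $\Lambda^+$ in $\mathrm{PSL}(2,\R)$.
\end{proof}

We can now prove our main theorem, which we restate.

\medskip\noindent
\textbf{Theorem \ref{thm:triangle}.} \emph{The Hitchin component $\Hit_d(\Lambda)$ is totally bounded for the pressure metric. In particular, it has finite diameter and its metric completion is compact. Moreover, the renormalized length spectrum extends continuously to the completion.}

\begin{proof}
The Hilbert current of a point of $\Hit_d(\Lambda)$ is $\Lambda$-invariant, because its length spectrum is. The projective classes of $\Lambda^+$-invariant currents form a compact set, and all of them are filling by Lemma \ref{lem:triangle}. So $\Hit_d(\Lambda)$ is Thurston bounded by Lemma \ref{lem:filling}, and totally bounded by Proposition \ref{prop:bounded}. It is connected, so all distances are finite, and hence so is the diameter.

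It remains to show that $\rho\mapsto L_\rho(\gamma)$ is uniformly continuous for each $\gamma$. After passing to a power, we may assume that $\gamma=g_w$ for a cycle $w$. By Lemma \ref{lem:Zn}, the estimates of Section \ref{sec:variance} hold uniformly on $\Hit_d(\Lambda)$. In particular, Lemma \ref{lem:gibbs} gives
\[
\Big|L_\rho(g_w)+\frac1n\log\mu[w^n]\Big|\leq\frac Cn .
\]
Fix $n$, and let $u$ be the indicator function of $[w^n]$. The derivative of $\mu[w^n]$ in a direction $v$ is $-\sum_{t\in\mathbb Z}\Cov_\mu(u,\psi\circ\sigma^t)$; see \cite[Chapter 4]{PP}. Its absolute value is at most $\Var(u)^{1/2}\Var(\psi)^{1/2}$. By Lemma \ref{lem:mixing} and \eqref{eq:pressure}, this is at most $C_{w,n}\|v\|_{\mathbf P}$. Also, $\mu[w^n]$ is bounded below independently of $\rho$. So $L_\rho(g_w)$ is a uniform limit of Lipschitz functions of $\rho$.
\end{proof}

\subsection{Convex projective surfaces}
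\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Part (2) follows from Lemma \ref{lem:filling} and Theorem \ref{thm:main}.

For part (1), we make the estimate of \cite{Tho} and \cite[Section 5]{DM} uniform. Let $\rho$ correspond to a hyperbolic metric $g$ in the given compact set and a cubic differential $Q$, with supremum norm $\|Q\|$. The Hilbert metric of $\rho$ is bi-Lipschitz to its Blaschke metric $b$, with a universal constant \cite{BH}. The maximum principle for Wang's equation gives
\[
\max\big(g,\ c\,|Q|^{2/3}\big)\leq b\leq C\big(1+\|Q\|^{2/3}\big)\,g ;
\]
see \cite{Lof,Lof2}.

The pairs $(g,Q)$ with $\|Q\|=1$ form a compact family, and $Q$ has a bounded number of zeros. So for each $\delta>0$, the norm of $Q$ is uniformly bounded below outside a bounded number of discs of radius $\delta$. Taking $\delta$ small, we see that a path in the universal cover whose endpoints are at $g$-distance one has length at least $c$ for the metric $|Q|^{2/3}$. Hence the length spectrum of this metric is at least $c'\ell_0$.

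By scaling, $\ell_\rho\asymp(1+\|Q\|^{1/3})\,\ell_0$ for all $Q$. This implies \eqref{eq:bilip}, and Theorem \ref{thm:main} applies.
\end{proof}

We end with what is left of the question for closed surfaces. By Theorem \ref{thm:cubic}, if a sequence in $\Hit_d(S)$ goes to infinity for $d_{\mathbf P}$, then every projective limit of its Hilbert currents has zero systole. In that regime $hR$ is unbounded, and the constants in Lemma \ref{lem:gibbs} degenerate.

\begin{que}
Is the set of $\rho\in\Hit_d(S)$ with $\inf_{\gamma\neq1}L_\rho(\gamma)\geq\varepsilon$ bounded for $d_{\mathbf P}$, for each $\varepsilon>0$? If so, is the bound independent of $\varepsilon$?
\end{que}

\end{document}
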